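\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb{R}}
\newcommand\LL{\mathcal{L}}
\newcommand\EE{\mathcal{E}}
\newcommand\Id{\mathrm{Id}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{On melting for the Stefan problem without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(T,x_*)$ be a singular free boundary point of the one-phase Stefan problem in $\RR^n$ whose blow-up has rank $d\ge2$. With no symmetry or smallness assumption, we show that at time $T-\tau$ the ice within distance $O(\sqrt\tau)$ of $x_*$ is asymptotic to $\lambda_d(\tau)E\times\RR^{n-d}$. Here $E\subset\RR^d$ is an ellipsoid with the capacity of the unit ball, and $\lambda_d$ is explicit and universal. In three dimensions the rates for a vanishing piece of ice and for a pinching neck are, respectively,
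\[
\lambda_3(\tau)=4\sqrt\pi\,\frac{\sqrt\tau}{|\log\tau|},\qquad
\lambda_2(\tau)=2e^{-\frac{1+\gamma}2}\sqrt\tau\,e^{-\sqrt{|\log\tau|/2}},
\]
where $\gamma$ is Euler's constant. The first regime is stable under non-radial perturbations. For radial temperatures of arbitrary sign and $n\ge3$, we show that the known stable and excited rates are the only ones.
\end{abstract}
\maketitle

\section{Introduction}
The one-phase Stefan problem models a body of ice $K(t)\subset\RR^n$, held at temperature zero, in water of temperature $u$:
\begin{equation}\label{stefan}
\left\{\begin{aligned}
&\partial_tu-\Delta u=0&&\text{outside }K(t),\\
&u=0&&\text{on }K(t),\\
&\partial_{\vec n}u=\mathcal V&&\text{on }\partial K(t).
\end{aligned}\right.
\end{equation}
Here $\vec n$ points into the water and $\mathcal V$ is the speed at which the ice recedes. When $u\ge0$, weak solutions exist globally. The transform $w=\int_0^tu$ of Duvaut \cite{D,FK} turns \eqref{stefan}, inside the initial ice, into
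\begin{gather}
\Delta w-\partial_tw=\chi_{\{w>0\}},\qquad w\ge0,\label{obs}\\
u=\partial_tw>0\quad\text{in }\{w>0\},\label{mon}
\end{gather}
with $K(t)=\{w(t,\cdot)=0\}$. We call a local solution of \eqref{obs}--\eqref{mon} a \emph{melting solution}.

By \cite{C,KN,B}, the free boundary of a melting solution is smooth except at the \emph{singular points} $(T,x_*)$, where
\begin{equation}\label{sing}
w(T+t,x_*+x)=p(x)+o(|x|^2+|t|),\qquad p(x)=\tfrac12x\cdot Ax,\quad A\ge0,\quad\tr A=1.
\end{equation}
The rank $d$ of $A$ will be called the rank of the point. If $d=n$, a piece of ice vanishes. If $2\le d<n$, a neck pinches. If $d=1$, two fronts collide; this case was analysed in depth by Figalli, Ros-Oton and Serra \cite{FRS}.

Sharp rates for $d\ge2$ have so far been obtained under radial symmetry. Write $\tau=T-t$. Radial melting solutions were constructed by Herrero and Vel\'azquez \cite{HV}. Had\v zi\'c and Rapha\"el \cite{HR} proved the radial stability of the planar rate $\sqrt\tau e^{-\sqrt{|\log\tau|/2}+O(1)}$. In $\RR^3$, Zhang \cite{Z} obtained a radially stable regime with radius $4\sqrt\pi\sqrt\tau/|\log\tau|$ and excited regimes with radius $c\tau^{(k+1)/2}$, $k\ge1$. That paper asks whether stability persists for non-radial perturbations. Kriventsov and Weiss \cite{KW} recently proved that every radial solution with positive water temperature, with one or two phases, melts at the fundamental rate. They obtain the sharp constant for $n\ge3$, and the rate $\sqrt\tau e^{-(1+o(1))\sqrt{|\log\tau|/2}}$ for $n=2$.

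Without symmetry, formal asymptotics predict ellipsoids \cite{AHV,MKR}. The best rigorous bounds we know are due to Fioravanti, Ros-Oton and Torres-Latorre \cite{FRT}. For $d=n\ge3$ and any $\delta>0$, they place the free boundary between the radii
\[
c\sqrt\tau\,e^{-|\log\tau|^\delta}\qquad\text{and}\qquad C\sqrt\tau\,|\log\tau|^{-\frac1{n-2}+\delta}.
\]
For $d=n=2$ their radii are of order $\sqrt\tau\exp(-|\log\tau|^{\frac12\pm\delta})$. For necks they prove non-optimal bounds and expect very diverse behaviours.

We determine the rate, the constant and the shape at every singular point of rank $d\ge2$. Rotate the coordinates so that $x=(x',z)\in\RR^d\times\RR^{n-d}$ and $p=\frac12\sum_{i\le d}a_ix_i^2$. It is classical \cite{DF} that there is an ellipsoid $E=\{\sum_{i\le d}x_i^2/\ell_i^2\le1\}\subset\RR^d$, unique up to dilation, such that
\begin{equation}\label{ell}
a_i=\frac J2\int_0^\infty\frac{d\xi}{(\ell_i^2+\xi)\,\Pi(\xi)},\qquad
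\Pi(\xi)=\prod_{j\le d}(\ell_j^2+\xi)^{1/2},\quad J=\ell_1\cdots\ell_d.
\end{equation}
We give $E$ the capacity of the unit ball. This means $\int_0^\infty d\xi/\Pi=\frac2{d-2}$ if $d\ge3$, and $\ell_1+\ell_2=2$ if $d=2$. With $\gamma$ denoting Euler's constant, set
\[
\begin{aligned}
\lambda_d(\tau)&=\sqrt\tau\Big(\frac{2^d\,\Gamma(d/2)}{(d-2)^2|\log\tau|}\Big)^{\frac1{d-2}},&
\Theta(\tau)&=\frac{J}{2(d-2)}\frac{\lambda_d(\tau)^2}\tau&&(d\ge3),\\
\lambda_2(\tau)&=2e^{-\frac{1+\gamma}2}\sqrt\tau\,e^{-\sqrt{|\log\tau|/2}},&
\Theta(\tau)&=\frac{J\sqrt{2|\log\tau|}}4\,\frac{\lambda_2(\tau)^2}\tau&&(d=2).
\end{aligned}
\]

\begin{theorem}[Melting dynamics]\label{th1}
Let $(T,0)$ be a singular point of rank $d\ge2$ of a melting solution in $\RR^n$. Then the following hold.
\begin{itemize}
\item Rate and shape: for all $\eps\in(0,1)$, $R>0$ and all sufficiently small $\tau>0$,
\begin{equation}\label{shape}
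(1-\eps)\lambda_d(\tau)E\times\RR^{n-d}\ \subset\ K(T-\tau)\ \subset\ (1+\eps)\lambda_d(\tau)E\times\RR^{n-d}
\end{equation}
inside $B_{R\sqrt\tau}$. If $d=n$, this holds inside a fixed ball $B_{r_0}$.
\item Temperature: as $r\to0$,
\begin{equation}\label{outer}
\frac{w(T+r^2t,rx)-r^2p(x)}{r^2\,\Theta(r^2)}\to t+\frac{|x'|^2}{2d}\quad\text{in }C^\infty_{\rm loc}(\{t\le0,\ x'\ne0\}),
\end{equation}
\begin{equation}\label{supu}
\sup_{(T-r^2,T]\times B_r}u=(1+o(1))\,\Theta(r^2).
\end{equation}
\item Non-concentration of energy: if $d=n$, then $\nabla u(t)\to\nabla u(T)$ in $L^2(B_{r_0})$ as $t\uparrow T$.
\end{itemize}
\end{theorem}

\begin{theorem}[Non-radial stability]\label{th2}
{\rm(a)} Let $w$ be a melting solution in an open set $\mathcal U$, with a singular point $(T,x_*)$ of rank $n$. There is $r_0>0$, and for each $\eps>0$ there is $\delta>0$, with the following property. Every melting solution $\tilde w$ with $|\tilde w-w|\le\delta$ in $\mathcal U$ has exactly one singular point $(\tilde T,\tilde x)$ in $(T-r_0^2,T+r_0^2)\times B_{r_0}(x_*)$. This point has rank $n$, it is the last point of ice in $B_{r_0}(x_*)$, and
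\[
|\tilde T-T|+|\tilde x-x_*|+|\tilde A-A|\le\eps .
\]
{\rm(b)} In $\RR^3$, suppose that the ball $K_0=\overline B_1$ melts in finite time, from a bounded radial temperature $u_0\ge0$. Let $\tilde K_0$ be compact with $B_{1/2}\subset\tilde K_0\subset B_2$, and let $\tilde u_0\ge0$ be bounded and vanish on $\tilde K_0$. If $\|\tilde u_0-u_0\|_{L^2}+|\tilde K_0\triangle K_0|$ is small, then the perturbed ice vanishes at a single point at a time $\tilde T$. It is asymptotic, in the sense of \eqref{shape}, to a translate of
\[
4\sqrt\pi\,\frac{\sqrt{\tilde T-t}}{|\log(\tilde T-t)|}\,\tilde E ,
\]
where $\tilde E$ is an ellipsoid close to the unit ball and of the same capacity.
\end{theorem}

\begin{theorem}[Completeness of the radial rates]\label{th3}
Let $n\ge3$. Let $u$ be a bounded radial classical solution of \eqref{stefan} on $[0,T)\times\RR^n$, of arbitrary sign, with $K(t)=\overline B_{\lambda(t)}$ and $0<\lambda(t)\to0$ as $t\to T<\infty$. Then either $\lambda(t)=(1+o(1))\lambda_n(T-t)$, or
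\[
\lambda(t)=(c+o(1))(T-t)^{\frac{k+1}2}\quad\text{for some $c>0$ and some integer }k\ge1 .
\]
\end{theorem}

\begin{remark}
Theorem \ref{th2} answers the stability question of \cite{Z} for nonnegative temperatures. Theorem \ref{th3} is the converse of the main theorem of \cite{Z}. It applies to every $H^2$ solution in the sense of that paper which melts in finite time, since such solutions are bounded by the maximum principle. For $d=n$, \eqref{supu} gives the temperature bounds at the singular point that are left open in \cite[\S\S1.1--1.2]{FRT}. The constant in $\lambda_2$ sharpens the fundamental one-phase rate of \cite{HR,KW} even for radial solutions.
\end{remark}

\begin{remark}
The range $d\ge2$ is optimal. For $d=1$ there is no universal law: $u=e^{c(|x_1|+ct)_+}-1$, $t<0$, melts a slab of half-width $c|t|$ for any $c>0$. We do not treat two phases, or non-radial temperatures that change sign near the singular point.
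\end{remark}

The proof of Theorem \ref{th1} has three parts.

(i) \emph{Outer region.} In self-similar variables, $w-p$ is close to a quadratic Hermite polynomial. This is the second blow-up of \cite{FRS}. We repeat their frequency argument in the form we need.

(ii) \emph{Inner region.} Comparison with stationary solutions shows that each cross-section of the ice is almost a dilate of $E$, whose size is read off from that polynomial. Ellipsoidal cross-sections also play a role in the stationary theory \cite{EFW}.

(iii) \emph{Modulation.} The coefficients of the polynomial are driven by Gaussian moments of the ice, so (ii) closes a system of differential equations. This is in the spirit of \cite{FiK}, and of the radial reductions in \cite{HR,Z,KW}. The main point is a monotonicity property of the system, which forces every neck to become cylindrical. For $d=2$ the leading system has a continuum of equilibria. We reach the next order with logarithmic test functions, which play the role of the corrected eigenfunctions of \cite{HR}.

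\medskip
\noindent\textbf{Notations.} We put $m=n-d$, $Q_\rho=(-\rho^2,0]\times B_\rho$ and $w_r(t,x)=r^{-2}w(r^2t,rx)$. For $y=(y',z)\in\RR^d\times\RR^m$,
\[
G(y)=(4\pi)^{-n/2}e^{-|y|^2/4},\qquad g(z)=(4\pi)^{-m/2}e^{-|z|^2/4},\qquad\LL=\Delta-\tfrac12y\cdot\nabla .
\]
The scalar product and norm of $L^2_G=L^2(G\,dy)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. Constants may depend on the solution unless stated otherwise. If $m=0$, all terms in $z$ are absent and $\int g=1$.

Section \ref{s2} treats the inner region and Section \ref{s3} the outer region. The modulation equations are derived in Section \ref{s4} and integrated in Section \ref{s5}. The theorems are proved in Section \ref{s6}.

\section{Spectral analysis and stationary profiles}\label{s2}

\subsection{Properties of the harmonic oscillator}
The operator $-\LL$ is self-adjoint on $L^2_G$. Its eigenvalues are $j/2$, $j=0,1,\dots$, and its eigenfunctions are the Hermite polynomials of degree $j$. The radial eigenfunctions are Laguerre polynomials in $|y|^2/4$. There is one for each integer eigenvalue, and none vanishes at $0$. The orthogonal projection of $v$ on $\mathcal N=\ker(\LL+1)$ is
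\begin{equation}\label{proj}
\tfrac12y\cdot My-\tr M,\qquad M=\int v\,D^2G\,dy,\qquad D^2G=\big(\tfrac14y\otimes y-\tfrac12\Id\big)G .
\end{equation}
The embedding $H^1_G\subset L^2_G$ is compact. Since $d\ge2$, the set $\{y'=0\}$ has zero capacity, so $C_c^\infty(\{y'\ne0\})$ is dense in $H^1_G$.

\subsection{Properties of the obstacle problem}
We use two known results on melting solutions. Both are stated in \cite[Section 3]{FRS}.
\begin{itemize}
\item[(F1)] \cite{C,CF,KN,B} The temperature is continuous, and $|\partial_tw|+|D^2w|$ is locally bounded in terms of $\sup w$. A free boundary point is either singular or regular. At a regular point the rescalings converge to $\frac12(e\cdot x)_+^2$, $|e|=1$, locally uniformly in $\RR\times\RR^n$. Near such a point the free boundary is smooth and $w$ is smooth up to it.
\item[(F2)] \cite{FRS} On each compact subset of the domain there is $C$ such that $D^2w\ge-C\,\partial_tw\,\Id$ in $\{w>0\}$.
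\end{itemize}
We also use two elementary properties of all solutions of \eqref{obs}.
\begin{itemize}
\item[(F3)] If $w_1,w_2$ are solutions, then $(w_1-w_2)_+$ and $|w_1-w_2|$ are subcaloric. Indeed, $(\Delta-\partial_t)(w_1-w_2)\ge0$ where $w_1>w_2$.
\item[(F4)] If $w(0,0)>0$, then $\sup_{Q_\rho}w\ge\rho^2/(2n+1)$. This is the maximum principle for $w-\frac{|x|^2-t}{2n+1}$ in $Q_\rho\cap\{w>0\}$.
\end{itemize}
Recall the mean value inequality $\sup_{Q_\rho}\phi\le C\rho^{-n-2}\iint_{Q_{2\rho}}\phi$ for subcaloric $\phi\ge0$.

\subsection{The ellipsoidal profile}
Let $U$ be the Newtonian potential of $E$ (logarithmic if $d=2$), so that $-\Delta U=\chi_E$. By \eqref{ell} and the classical formula for the potential of an ellipsoid,
\[
W(x'):=p+U-U(0)=\frac J4\int_0^\infty\Big(\sum_{i\le d}\frac{x_i^2}{\ell_i^2+\xi}-1\Big)_+\frac{d\xi}{\Pi(\xi)} .
\]
Hence $W_c(x)=c^2W(x'/c)$ is a stationary solution of \eqref{obs} with zero set $cE\times\RR^m$. If $d\ge3$, then $W-p$ is bounded and tends to $-\frac J{2(d-2)}$ at infinity. If $d=2$, then $W-p=-\frac J4\log(1+|x'|^2)+O(1)$. For small $H>0$ define $\varrho(H)>0$ by
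\begin{equation}\label{rho}
\varrho(H)^2=\frac{2(d-2)}JH\quad(d\ge3),\qquad\varrho(H)^2=\frac{4H}{J|\log H|}\quad(d=2).
\end{equation}
Then, for fixed $c>0$ and $H\to0$,
\begin{equation}\label{match}
\begin{aligned}
|W_{c\varrho(H)}-p|&\le CH&&\text{for }|x'|\le1,\\
W_{c\varrho(H)}-p&=-(c^2+o(1))H&&\text{uniformly for }|\log H|^{-1}\le|x'|\le1 .
\end{aligned}
\end{equation}

\begin{lemma}[Cross-sections]\label{inner}
Let $H_j\to0^+$, and let $w_j$ solve \eqref{obs} in $Q_1$ with $|w_j-p|\le C_0H_j$. Put $\varrho_j=\varrho(H_j)$ and $S_j=\{x':|x'|<1,\ w_j(0,x',0)=0\}$.
\begin{itemize}
\item[(a)] If $C_0=1$, then $S_j\subset3\varrho_jE$ for large $j$.
\item[(b)] Suppose that $(w_j-p)/H_j\to q$ a.e., with $q$ continuous. Put $q_0=q(0,0)$ and $c_*=\sqrt{(-q_0)_+}$. For fixed $c$ and large $j$, we have $S_j\subset c\varrho_jE$ if $c>c_*$, and $S_j\supset c\varrho_jE$ if $0<c<c_*$. If $q_0>0$, then $w_j(0,0)>0$ for large $j$.
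\end{itemize}
\end{lemma}
Since the sequence is arbitrary, (a) holds for all solutions once $H$ is below a threshold depending only on $p$.

\begin{proof}
\textbf{Step 1: Comparison in a thin tube.} Let $\delta_j=|\log H_j|^{-1}$, so that $\varrho_j=o(\delta_j)$ and $H_j\delta_j^2=o(\varrho_j^2)$. Fix $c>0$ and $\rho<1/4$, and put $\Sigma_j=Q_{2\rho}\cap\{|x'|=\delta_j\}$. Let $\phi$ be one of the functions $\pm(w_j-W_{c\varrho_j})$, and suppose that $\phi\le0$ on $\Sigma_j$. By \eqref{match}, $\phi\le CH_j$. By (F3), in the tube $\{|x'|\le\delta_j,\ |z|\le\rho,\ -\rho^2\le t\le0\}$ we have
\[
\phi\le CH_j\rho^{-2}\Big(|z|^2-t+\frac{2m+1}{2d}(\delta_j^2-|x'|^2)\Big),
\]
since the right side is caloric and dominates $\phi_+$ on the parabolic boundary. Thus $\phi\le o(\varrho_j^2)$ in $Q_{\delta_j}$.

On $S_j$ we have $p\le C_0H_j$, so $|x'|<\delta_j$ there. Also, $W$ has a positive lower bound outside each neighbourhood of $E$. This gives the first implication below. The second follows from (F4), on cylinders whose radius is a small multiple of $\varrho_j$:
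\begin{equation}\label{imp}
\begin{aligned}
W_{c\varrho_j}\le w_j\text{ on }\Sigma_j&\ \Longrightarrow\ S_j\subset(c+o(1))\varrho_jE,\\
W_{c\varrho_j}\ge w_j\text{ on }\Sigma_j&\ \Longrightarrow\ S_j\supset(c-o(1))\varrho_jE.
\end{aligned}
\end{equation}
Taking $c=2$ and using \eqref{match} proves (a).

\textbf{Step 2: Matching.} Let $U_j=W_{c_*\varrho_j}$ if $q_0<0$, and $U_j=p+q_0H_j$ otherwise. In both cases $U_j$ solves \eqref{obs}, and $(w_j-U_j)/H_j\to q-q_0$ boundedly a.e. By (F3) and the mean value inequality,
\[
\limsup_{j\to\infty}H_j^{-1}\sup_{Q_{2\rho}}|w_j-U_j|\le C\sup_{Q_{4\rho}}|q-q_0| .
\]
The right side tends to $0$ with $\rho$, which proves the last assertion of (b). By \eqref{match}, it also follows that $(w_j-p)/H_j$ is as close to $q_0$ on $\Sigma_j$ as we wish, for $\rho$ small and $j$ large. The inclusions now follow from \eqref{match} and \eqref{imp}.
\end{proof}

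\section{Renormalised equations and energy estimates}\label{s3}
The conclusions of the theorems are unchanged by translations and by a fixed parabolic rescaling. We therefore assume that $w$ solves \eqref{obs} in $\overline Q_1$, that $|\partial_tw|+|D^2w|\le C_1$, and that \eqref{sing} holds for $t\le0$ with $(T,x_*)=(0,0)$. We indicate where \eqref{mon} is used.

Fix a radial $\eta\in C_c^\infty(B_1)$ with $\eta\ge0$ and $\eta=1$ on $B_{1/2}$. Set
\begin{gather*}
V=\eta(w-p),\qquad r=e^{-s/2},\qquad v(s,y)=V_r(-1,y),\\
K_s=\{y:|y|<\tfrac1{2r},\ w_r(-1,y)=0\}.
\end{gather*}
Then $(\partial_t-\Delta)V=\chi_{K(t)\cap B_{1/2}}+F$, where $F$ is bounded and vanishes for $|x|<1/2$. Hence
\begin{equation}\label{ren}
\partial_sv=(\LL+1)v+\chi_{K_s}+F(-r^2,ry),\qquad v=-p\ \text{ on }K_s .
\end{equation}
The functions $v$, $\nabla v$, $D^2v$, $\partial_sv$ are $O(1+|y|^2)$. The set $K_s$ eventually leaves every compact subset of $\{y'\ne0\}$. We write $\EE=\EE(s)$ for any quantity which is $O(\exp(-ce^s))$ with $c>0$. The norm of the last term in \eqref{ren} is of this size. A prime on a function of $s$ denotes $d/ds$. Put
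\[
h=\|v\|,\qquad D=\|\nabla v\|^2-\|v\|^2,\qquad I=\int_{K_s}pG,\qquad\mu=\int_{K_s}G .
\]

\begin{lemma}[Energy identities]\label{energy}
We have
\begin{equation}\label{en}
\tfrac12(h^2)'=-D-I+\EE,\qquad D=2\int_s^\infty\|\partial_sv\|^2+\EE .
\end{equation}
For $S\ge1$, $s\ge\log S$, $-S/2\le t\le0$ and $x\in\RR^n$,
\begin{equation}\label{pt}
|V_r(t,x)|\le CS\,(h+\EE)(s-\log S)\,e^{|x|^2/S}.
\end{equation}
The constants depend only on $n$ and $C_1$. Both statements remain true if $V$ and $I$ are defined with any other quadratic form $\bar p\ge0$, $\Delta\bar p=1$, in place of $p$.
\end{lemma}
\begin{proof}
The first identity is \eqref{ren} tested with $v$. Since $\partial_sv=0$ a.e. on the ice, testing with $\partial_sv$ gives $D'=-2\|\partial_sv\|^2+\EE$. Moreover $v$ tends in $H^1_G$ to $0$, or to $p-\bar p\in\mathcal N$. So $D\to0$, and \eqref{en} follows.

By scaling, it suffices to prove \eqref{pt} for $S=1$. Since $V\le0$ on the ice, Kato's inequality gives $(\partial_t-\Delta)|V|\le|F|$. Apply Duhamel's formula to $|V_r|$ from time $-1$. By Cauchy--Schwarz, the initial datum contributes at most
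\[
Ch\Big(\int e^{-|x-y|^2/2+|y|^2/4}dy\Big)^{1/2}\le Che^{|x|^2/4}.
\]
The source is bounded and supported in $\{|y|\ge\frac1{2r}\}$. It contributes at most $Ce^{-c/r^2}$ if $|x|\le\frac1{4r}$, and at most $C$ otherwise. Both bounds are at most $\EE e^{|x|^2}$.
\end{proof}

\begin{lemma}[Slow decay]\label{slow}
If \eqref{mon} holds, then for each $\eps>0$ we have $h(s)\ge c_\eps e^{-\eps s}$ for large $s$.
\end{lemma}
\begin{proof}
The constant $1$ is a limit in $H^1_G$ of functions in $C_c^\infty(\{y'\ne0\})$. So there is a smooth connected domain $\mathcal O\Subset\{y'\ne0\}$ on which the first Dirichlet eigenvalue of $-\LL$ is less than $\eps$. For large $s$, the function $\bar u(s,y)=\partial_tV_r(-1,y)=u(-r^2,ry)$ is positive on $\overline{\mathcal O}$ and solves $\partial_s\bar u=\LL\bar u$. Comparison with the first eigenfunction gives $\bar u(s,y_0)\ge ce^{-\eps s}$ at a fixed $y_0\in\mathcal O$. On the other hand, $V_r$ is caloric near $(-1,y_0)$. Interior estimates and \eqref{pt} give $\bar u(s,y_0)\le C(h+\EE)(s-\log4)$.
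\end{proof}

\begin{proposition}[Outer profile]\label{freq}
Suppose that $h(s)\ge e^{-Cs}$ for large $s$. Then there is $k\ge0$ such that $h(s+s_1)/h(s)\to e^{-ks_1}$ as $s\to\infty$, locally uniformly in $s_1$. Every sequence $s\to\infty$ has a subsequence along which $v/h\to q$ in $L^2_G$, where $\|q\|=1$ and $(\LL+1+k)q=0$. Along this subsequence, $V_r/h$ is locally bounded in $\{t\le0\}$ and converges in $C^\infty_{\rm loc}(\{t\le0,\ x'\ne0\})$ to the caloric polynomial $|t|^{1+k}q(x/\sqrt{|t|})$.
\end{proposition}
\begin{proof}
Let $\hat v=v/h$, $\iota=I/h^2$ and $N=2h^{-2}\int_s^\infty\|\partial_sv\|^2\ge0$. The lower bound on $h$ serves only to ensure that $\EE$, divided by a power of $h$, is again $\EE$. From \eqref{en} and $\|\partial_sv\|^2/h^2=\|\partial_s\hat v\|^2+(h'/h)^2$ we get
\[
-h'/h=N+\iota+\EE,\qquad\tfrac12N'=-\|\partial_s\hat v\|^2-\iota(N+\iota)+\EE .
\]
Hence $N$ has a limit $k\ge0$, and $\int^\infty(\|\partial_s\hat v\|^2+\iota^2)<\infty$. This gives the claim on $h$.

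Next, $\|\nabla\hat v\|^2=1+N+\EE$ is bounded. Along a subsequence, $\hat v(s+s_1)$ therefore converges in $L^2_G$, locally uniformly in $s_1$, to some $q\in H^1_G$ independent of $s_1$. Passing to the limit in \eqref{ren} gives $(\LL+1+k)q=0$ in $\{y'\ne0\}$, and then in $\RR^n$ by density. The last assertion follows from \eqref{pt} and interior estimates for the heat equation.
\end{proof}

\section{Modulation equations}\label{s4}
In Sections \ref{s4} and \ref{s5} we assume that Proposition \ref{freq} applies with $k=0$, and that either \eqref{mon} holds or $m=0$. By Lemma \ref{slow}, this covers every melting solution. The modulation parameters are
\begin{equation}\label{par}
X(s)=\frac d2\int_s^\infty\mu,\qquad Z(s)=-\int_s^\infty\!\!\int_{K_{s_1}}D_z^2G\,dy\,ds_1,\qquad\beta=\frac ZX,\qquad\kappa=\tr\beta .
\end{equation}
To the symmetric $m\times m$ matrix $\beta$ we attach the polynomial
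\[
f(z)=f_\beta(z)=1+\kappa-\tfrac12z\cdot\beta z,\qquad\text{which satisfies }\int fg\,dz=1 .
\]

\begin{lemma}[Decomposition]\label{dec}
The integrals in \eqref{par} converge. For large $s$ we have $C^{-1}h\le X\le Ch$, $|\beta|\le C$ and $1+\kappa\ge c>0$. The matrix $M$ of \eqref{proj} satisfies
\begin{equation}\label{M}
M=\begin{pmatrix}\frac Xd\Id&0\\0&Z\end{pmatrix}+O(h^{3/2}).
\end{equation}
In $C^\infty_{\rm loc}(\{t\le0,\ x'\ne0\})$,
\begin{equation}\label{V}
V_r=\frac X{2d}|x'|^2+\frac12z\cdot Zz+(X+\tr Z)t+o(h).
\end{equation}
\end{lemma}
\begin{proof}
By Proposition \ref{freq}, the distance from $v$ to $\mathcal N$ is $o(h)$. So $|M|$ is comparable to $h$, and in particular $M\to0$. By \eqref{ren},
\[
M'=\int_{K_s}\big(\tfrac14y\otimes y-\tfrac12\Id\big)G+\EE .
\]
By \eqref{en}, $\int_s^\infty\int_{K}|y'|^2G\le C\int_s^\infty I\le Ch^2$. Integrating the equation for $M_{11}$ now gives $\int_s^\infty\mu\le Ch$. The equation for the trace of the $z$-block then gives $\int_s^\infty\int_K|z|^2G\le Ch$. By Cauchy--Schwarz, $\int_s^\infty\int_K|y'||z|G\le Ch^{3/2}$. This proves \eqref{M}, and \eqref{V} follows from Proposition \ref{freq}. If $m=0$ we are done.

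Let $m\ge1$. By definition, $Z\le\frac Xd\Id$. By \eqref{mon} and \eqref{V}, $X+\tr Z\ge-o(h)$. Hence $|Z|\le CX+o(h)$. Together with \eqref{M}, this shows that $X$ is comparable to $h$ and that $\beta$ is bounded. Finally, (F2) in the $z$ directions and \eqref{V} give $\kappa\ge-C(1+\kappa)-o(1)$. That is, $(1+C)(1+\kappa)\ge1-o(1)$.
\end{proof}

We now set
\[
b=\varrho(X),\qquad\sigma=\log(1/X),\qquad K_s(z)=\{y':|y'|<1,\ (y',z)\in K_s\}.
\]
Since $k=0$, we have $\sigma=o(s)$. Let $c_d=2^{1-d}/(d\,\Gamma(d/2))$. This is $(4\pi)^{-d/2}$ times the volume of the unit ball of $\RR^d$.

\begin{lemma}[Moments of the ice]\label{mom}
{\rm(a)} Let $s_j\to\infty$, $\beta(s_j)\to\bar\beta$, $z_j\to z$, and put $c_*=\sqrt{f_{\bar\beta}(z)_+}$. For fixed $c$ and large $j$, we have $K_{s_j}(z_j)\subset c\,b(s_j)E$ if $c>c_*$, and $K_{s_j}(z_j)\supset c\,b(s_j)E$ if $0<c<c_*$.

{\rm(b)} For each polynomial $P(z)$, with $f=f_{\beta(s)}$,
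\begin{equation}\label{m1}
\int_{K_s}PG=c_dJb^d\Big(\int Pf_+^{d/2}g+o(1)\Big).
\end{equation}
If $d=2$, then also $\int_{K_s}|y'|^2(1+|\log|y'||)G=o(b^2)$, and
\begin{equation}\label{m2}
\int_{K_s}P\Big(1+\log\frac{|y'|^2}{b^2}\Big)G=\frac J4b^2\Big(\int Pf_+\log f_+\,g+o(1)\Big).
\end{equation}
\end{lemma}
\begin{proof}
For (a), apply Lemma \ref{inner}(b) to $w_{r_j}(t-1,x+(0,z_j))$ with $H_j=X(s_j)$. By \eqref{V}, $q_0=-f_{\bar\beta}(z)$.

For (b), let $R^2=8n\sigma$. The region $|y|>R$ contributes $O(X^n)=o(b^d)$ to each integral. Take $S=64n$ in \eqref{pt}. Since $rR\to0$, we obtain
\[
|w_r-p|\le CXe^{|x|^2/S}\qquad\text{for }|x|\le R+1,\ -2\le t\le-1 .
\]
In particular $|y'|^2\le CX^{3/4}$ on $K_s\cap B_R$. For $|z|\le R$, apply Lemma \ref{inner}(a) in the unit cylinder with top centre $(-1,(0,z))$, with $H=CXe^{2|z|^2/S}\le CX^{3/4}$. By \eqref{rho},
\[
K_s(z)\subset Cb\,e^{|z|^2/S}E .
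\]
Substitute $y'=b\xi$, and take any sequence along which $\beta$ converges. Since $d/S<1/4$, the last inclusion allows dominated convergence. By (a), the rescaled cross-sections converge to $\sqrt{f_+}\,E$. This gives \eqref{m1}, and the bound on $|y'|$ then gives the $o(b^2)$ estimate.

For $d=2$, the mean of $\log|\xi|^2$ over $E$ is $-1+2\log\frac{\ell_1+\ell_2}2=-1$. Thus $\int_{\sqrt fE}(1+\log|\xi|^2)d\xi=\pi Jf\log f$ for $f>0$, which gives \eqref{m2}.
\end{proof}

\begin{lemma}[Leading order]\label{lead}
Let $\alpha=\beta/(1+\kappa)$, $a=\frac d2c_dJb^d$, and $d\nu=f^{d/2-1}\chi_{\{f>0\}}g\,dz$. Then, for a.e. $s$,
\begin{align}
X'&=-a\Big(\int f\,d\nu+o(1)\Big),\label{X}\\
\alpha'&=\frac a{(1+\kappa)X}\Big(\int\big(\beta-\tfrac12\beta z\otimes z\big)d\nu+o(1)\Big).\label{al}
\end{align}
\end{lemma}
\begin{proof}
Equation \eqref{X} is \eqref{m1} with $P=1$. One integration by parts gives $\int f_+^{d/2}D^2g=-\frac d4\int\beta z\otimes z\,d\nu$. So \eqref{m1} yields $Z'=-a(\frac12\int\beta z\otimes z\,d\nu+o(1))$. Since $f+\frac12z\cdot\beta z=1+\kappa$, it follows that
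\[
(X+\tr Z)'=-a\Big((1+\kappa)\int d\nu+o(1)\Big).
\]
Differentiating $\alpha=Z/(X+\tr Z)$ gives \eqref{al}.
\end{proof}

For $d=2$ we need one more order. In this case $X'=-\mu$ and $\frac J4b^2=X/\sigma$. Put
\begin{equation}\label{L}
L=\log\frac4{b^2}-\gamma=\sigma+\log\sigma+\log J-\gamma .
\end{equation}
Let $\zeta(z)=\frac14|z|^2-\frac m2$, so that $\Delta g=\zeta g$, and define
\[
\mu_\zeta=\int_{K_s}\zeta G=(\tr Z)',\qquad\omega_0=\int v(s,0,z)g\,dz,\qquad\omega_1=\int v(s,0,z)\zeta g\,dz .
\]
Note that $v(s,0,z)\ge0$, because $p(0,z)=0$.

\begin{lemma}[Second order for $d=2$]\label{second}
There are locally Lipschitz functions $R_0,R_1=o(X)$ such that, for a.e. $s$,
\begin{align}
L\mu&=X+\omega_0+\frac X\sigma\Big(\int f_+\log f_+\,g+o(1)\Big)-R_0',\label{i0}\\
(L+1)\mu_\zeta&=-\kappa X+\omega_1+\frac X\sigma\Big(\int\zeta f_+\log f_+\,g+o(1)\Big)-R_1'.\label{i1}
\end{align}
\end{lemma}
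\begin{proof}
Let $\xi=|y'|^2/4$ and $\psi=1-\xi$, and consider
\[
\Phi_0=\psi\,(\log\xi+\gamma-1)+2,\qquad\Phi_1=\zeta\,(\log\xi+\gamma).
\]
We have $\psi,\zeta\in\mathcal N$, $\LL\log\xi=4\pi\delta_0(y')-1$ and $\nabla\psi\cdot\nabla\log\xi=-1$. Hence
\[
(\LL+1)\Phi_0=4\pi\delta_0(y')-\psi,\qquad(\LL+1)\Phi_1=4\pi\zeta\,\delta_0(y')-\zeta .
\]
Under $G\,dy$ the variable $\xi$ has law $e^{-\xi}d\xi$, and
\[
\int_0^\infty e^{-\xi}\log\xi\,d\xi=-\gamma,\qquad\int_0^\infty(1-\xi)^2e^{-\xi}\log\xi\,d\xi=1-\gamma .
\]
These formulas, $\|\psi\|=1$ and symmetry show that $\Phi_0,\Phi_1\perp\mathcal N$. Therefore $R_i:=\langle v,\Phi_i\rangle=o(X)$.

Since $v(s,\cdot)$ is $C^{1,1}$ with compact support, we may test \eqref{ren} with $\Phi_i$. By \eqref{M}, $\langle v,\psi\rangle=-X$ and $\langle v,\zeta\rangle=\kappa X$ up to $O(X^{3/2})$. Thus
\[
R_0'=\omega_0+X+\int_{K_s}\Phi_0G+O(X^{3/2}),\qquad R_1'=\omega_1-\kappa X+\int_{K_s}\Phi_1G+O(X^{3/2}).
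\]
Put $l=1+\log(|y'|^2/b^2)$. Then $\Phi_0=l-L+O(|y'|^2(1+|\log|y'||))$ and $\Phi_1=\zeta\,(l-L-1)$. Lemma \ref{mom}(b) concludes the proof.
\end{proof}

\section{Integration of the modulation equations}\label{s5}

\begin{proposition}\label{int}
As $s\to\infty$, we have $\beta\to0$ and $b=(1+o(1))e^{s/2}\lambda_d(e^{-s})$.
\end{proposition}

We use the following observation. Let $\phi$ be bounded and locally Lipschitz, and let $\theta\ge0$ be locally integrable with $\int^\infty\theta=\infty$.
\begin{itemize}
\item[(O1)] Suppose that for each $\eps>0$ there is $c_\eps>0$ such that $\phi'\ge c_\eps\theta$ at a.e. large time where $\phi\ge\eps$. Then $\limsup\phi\le0$, since a late value above $\eps$ would force $\phi\to\infty$.
\item[(O2)] Suppose instead that this inequality holds where $\phi\le-\eps$. Then $\liminf\phi\ge0$, since $\phi$ must rise above $-\eps$ and cannot fall below it again.
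\end{itemize}

\begin{proof}
\textbf{Step 1: The eigenvalues of $\alpha$.} Let $m\ge1$. Suppose that $\beta e=\beta_ee$ with $|e|=1$, and write $z_e=z\cdot e$. By \eqref{al},
\[
e\cdot\alpha'e=\frac a{(1+\kappa)X}\big(\Lambda(\beta,e)+o(1)\big),\qquad\Lambda(\beta,e)=\beta_e\int\big(1-\tfrac12z_e^2\big)d\nu .
\]
On each line parallel to $e$, the density $\varphi=f^{d/2-1}\chi_{\{f>0\}}$ is a monotone function of $z_e^2$. It is nonincreasing if $\beta_e>0$ and nondecreasing if $\beta_e<0$. Since $1-\frac12z_e^2$ has Gaussian mean zero, we may subtract from $\varphi$ its value at $z_e^2=2$. The integrand then has the sign of $\beta_e$.

Hence $\Lambda\ge0$, with strict inequality if $\varphi$ is nonconstant on a set of lines of positive measure. Since $f(0)>0$, this happens if $\beta_e>0$. It also happens if $\beta_e<0$ and $d\ge3$. The function $\Lambda$ is continuous, and $\beta$ stays in a compact subset of $\{1+\tr\beta>0\}$. So in these two cases $\Lambda\ge c_\eps$ when $|\beta_e|\ge\eps$.

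The extreme eigenvalues of $\alpha$ are bounded and locally Lipschitz. At a.e. time their derivatives equal $e\cdot\alpha'e$, for a corresponding unit eigenvector $e$. Also $\int^\infty a/X=\infty$, by \eqref{X} and $X\to0$. Thus (O1) shows that
\begin{equation}\label{neg}
\text{every limit point of $\beta(s)$ is negative semidefinite.}
\end{equation}
If $d\ge3$, then (O2) applies to the least eigenvalue, and $\beta\to0$.

\textbf{Step 2: The rate for $d\ge3$.} For all $m\ge0$ we now have $\int f\,d\nu\to1$. Since $X=\frac J{2(d-2)}b^2$, equation \eqref{X} becomes
\[
(b^{2-d})'=\frac d2(d-2)^2c_d+o(1)=\frac{(d-2)^2}{2^d\,\Gamma(d/2)}+o(1).
\]
Integration gives the claim.

\textbf{Step 3: Necks with $d=2$.} Let $d=2$. By \eqref{neg}, $\int f_+g\to1$. Hence, by \eqref{m1},
\[
\sigma'=\frac\mu X=\frac{1+o(1)}\sigma,\qquad\kappa'=\frac{\mu_\zeta+\kappa\mu}X=O(\sigma').
\]
We may therefore use $\sigma$ as time. Since $R_i=o(X)$, for $\phi=1$ and for $\phi=\kappa$ we have
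\begin{equation}\label{tot}
\frac{\phi R_i'}\mu=\frac d{d\sigma}\Big(\frac{\phi R_i}X\Big)+o(1).
\end{equation}
We claim that
\begin{equation}\label{claim}
\beta\to0,\qquad\int^\sigma\frac{\omega_0}\mu\,d\sigma=o(\sigma).
\end{equation}
By \eqref{neg} and Lemma \ref{mom}(a), $v(s,0,z)=0$ for $|z|^2\le2m+8$ and large $s$. For $m=0$ this says $\omega_0=0$, and \eqref{claim} holds.

Let $m\ge1$. For $|z|^2\ge2m+8$ we have $\zeta+\kappa\ge1$. Hence $\omega_1+\kappa\omega_0\ge\omega_0\ge0$. Add $\kappa$ times \eqref{i0} to \eqref{i1}; the terms $\pm\kappa X$ cancel. Evaluate the extra term $\mu_\zeta$ by \eqref{m1}, divide by $\mu$, and use \eqref{tot}. For $\tilde\kappa=\kappa+(R_1+\kappa R_0)/(LX)=\kappa+o(1)$ we obtain
\begin{equation}\label{key}
L\frac{d\tilde\kappa}{d\sigma}\ge\frac{\omega_0}\mu+\Psi(\beta)+o(1),\qquad\Psi(\beta)=\int\big((\zeta+\kappa)f_+\log f_+-\zeta f_+\big)g .
\end{equation}

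The function $\Psi$ is continuous. We compute it for $\beta\le0$, where $f\ge1+\kappa>0$. Using $\Delta g=\zeta g$, $\Delta f=-\kappa$ and $\LL f=1-f$, integration by parts gives
\begin{gather*}
\int\zeta\,(f\log f-f)g=\int\Big(\frac{|\nabla f|^2}f-\kappa\log f\Big)g,\\
\int(f-1)\log f\,g=\int\frac{|\nabla f|^2}fg .
\end{gather*}
Consequently
\[
\Psi(\beta)=(1+\kappa)\int\frac{|\nabla f|^2}fg>0\qquad\text{for }\beta\le0,\ \beta\ne0 .
\]
By \eqref{neg} and compactness, $\Psi(\beta)\ge c_\eps$ at all large times where $\tilde\kappa\le-\eps$. Since $\int^\infty d\sigma/L=\infty$, (O2) gives $\liminf\kappa\ge0$. With \eqref{neg}, this yields $\beta\to0$. Integrating \eqref{key} by parts, and using $\tilde\kappa\to0$, we get
\[
0\le\int^\sigma\frac{\omega_0}\mu\,d\sigma\le L\tilde\kappa-\int^\sigma\tilde\kappa\,dL+o(\sigma)=o(\sigma).
\]
This proves \eqref{claim}.

\textbf{Step 4: The rate for $d=2$.} Divide \eqref{i0} by $\mu$. By \eqref{tot} and $\beta\to0$,
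\[
L=\frac{ds}{d\sigma}+\frac{\omega_0}\mu-\frac d{d\sigma}\Big(\frac{R_0}X\Big)+o(1).
\]
So \eqref{claim} gives $\int^\sigma L\,d\sigma=s+o(\sigma)$. By \eqref{L}, $\int^\sigma L\,d\sigma=\frac12(L-1)^2+O(\log^2\sigma)$. Therefore $L=1+\sqrt{2s}+o(1)$, and
\[
b=2e^{-(\gamma+L)/2}=(1+o(1))\,2e^{-\frac{1+\gamma}2}e^{-\sqrt{s/2}} .\qedhere
\]
\end{proof}

\section{Proof of the main theorems}\label{s6}

\subsection{Proof of Theorems \ref{th1} and \ref{th2}}
We place the singular point at $(0,0)$, and rescale so that the domain contains $[-4,4]\times\overline B_2$.

\textbf{Step 1: Rate and shape.} Take $\tau=e^{-s}$. For large $s$ we have $K_s\cap B_R\subset\{|y'|<1\}$. By Proposition \ref{int}, Lemma \ref{mom}(a) holds with $c_*=1$ along every sequence with $|z_j|\le R$. This is \eqref{shape}. If $d=n$, then \eqref{sing} gives $K(-\tau)\cap B_{r_0}\subset B_{\sqrt\tau}$ for small $r_0$ and $\tau$. So \eqref{shape} holds in $B_{r_0}$.

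\textbf{Step 2: Temperature.} By \eqref{rho} and Proposition \ref{int}, $X=(1+o(1))\Theta(r^2)$. So \eqref{outer} follows from \eqref{V}. Let $\phi_r=u(r^2t,rx)/X$. This function is nonnegative, and it is subcaloric by (F3) applied to time translates of $w$. Moreover
\[
\iint_{Q_4}\phi_r\le CX^{-1}\sup_{Q_4}|V_r|\le C .
\]
So $\phi_r$ is bounded in $Q_2$, and $\phi_r\to1$ where $x'\ne0$. The mean value inequality for $(\phi_r-1)_+$ gives \eqref{supu}.

\textbf{Step 3: Nearby singular points.} From now on $d=n$. We claim that for each $\eps>0$ there are $\rho,\delta>0$ with the following property. If $|\tilde w-w|\le\delta$ and $(t_1,x_1)$ is a singular point of $\tilde w$ with $|t_1|+|x_1|\le\delta$, then
\begin{equation}\label{near}
|\tilde w(t_1,x_1+x)-p(x)|\le\eps|x|^2\qquad\text{for }|x|\le\rho .
\end{equation}
Apply Lemma \ref{energy} to $\tilde w(t_1+\cdot,x_1+\cdot)$, taking for $\bar p$ the blow-up $p$ of $w$. The constants are uniform by (F1). By \eqref{en}, the corresponding norm satisfies $\tilde h(s)^2\le\tilde h(s_1)^2+\EE(s_1)$ for $s\ge s_1$. The right side is as small as we wish if we choose first $s_1$ large and then $\delta$ small. Now \eqref{pt}, with $S=1$, $t=0$ and $|x|=1$, gives \eqref{near}. In particular, the matrix at $(t_1,x_1)$ is within $2\eps$ of $A$.

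Fix $\eps_0>0$ with $p\ge2\eps_0|x|^2$, take the corresponding $\rho_0,\delta_0$, and let $2r_0<\min(\rho_0,\delta_0,1)$. Suppose that $|\tilde w-w|\le\delta_0$. Then any singular point $(t_1,x_1)$ of $\tilde w$ in $\mathcal C=(-r_0^2,r_0^2)\times B_{r_0}$ has rank $n$, and $\tilde K(t_1)\cap B_{\rho_0}(x_1)=\{x_1\}$.

For $t>t_1$ the ice in this ball is a null set. So $\partial_t\tilde w$ is caloric there, and it is positive by the strong maximum principle. Hence no ice remains in the ball after $t_1$. Since $B_{\rho_0}(x_1)\supset\overline B_{r_0}$, the cylinder $\mathcal C$ contains at most one singular point. All this applies in particular to $\tilde w=w$.

\textbf{Step 4: Stability.} Let $\eps_1>0$ be small. For small $\tau$, Step 3 shows that $w>0$ on the compact sets $\{\tau\}\times\overline B_{r_0}$ and $\{-\tau\}\times(\overline B_{r_0}\setminus B_{\eps_1})$. By Step 1, $w=0$ near $(-\tau,0)$. If $\delta$ is small, then $\tilde w>0$ on the same two sets, and $\tilde w(-\tau,0)=0$ by (F4).

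So the last time $\tilde T$ at which $\tilde K$ meets $\overline B_{r_0}$ satisfies $|\tilde T|\le\tau$, and a point $\tilde x$ of this intersection lies in $B_{\eps_1}$. The point $(\tilde T,\tilde x)$ is on the free boundary. It is not regular, since otherwise (F1) and (F4) would give ice near $\tilde x$ after $\tilde T$. Together with Step 3, this proves Theorem \ref{th2}(a).

For (b), let $\phi=u_0-\chi_{K_0}$. The Duvaut transform solves $\min\{w,\partial_tw-\Delta w-\phi\}=0$ with $w(0)=0$, and similarly for the perturbed data. By comparison,
\[
|\tilde w-w|(t)\le\int_0^te^{t_1\Delta}|\tilde\phi-\phi|\,dt_1\le Ct^{1/4}\|\tilde\phi-\phi\|_{L^2(\RR^3)} .
\]
Both functions are melting solutions over $B_{1/2}$. By symmetry, the extinction point $(T,0)$ of $w$ is singular with $A=\frac13\Id$, so (a) applies. At some time before $T$, $w$ is positive on $\overline B_2\setminus B_{r_0}$, and hence so is $\tilde w$. Thus $\tilde x$ is the last point of the whole ice, and \eqref{shape} gives (b).

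\textbf{Step 5: Non-concentration of energy.} By Step 3 and (F1), $u$ is a classical solution in $(-r_0^2,0)\times B_{r_0}$. Let $\chi\in C_c^\infty(B_{2\rho})$ equal $1$ on $B_\rho$, with $|\nabla\chi|\le C/\rho$. Integrating over the water, and using $\partial_tu=|\nabla u|^2$ on the interface, we find
\begin{align*}
\frac12\frac d{dt}\int\chi^2|\nabla u|^2&=-\int\chi^2(\partial_tu)^2-2\int\chi\,\partial_tu\,\nabla\chi\cdot\nabla u-\frac12\int_{\partial K(t)}\chi^2|\nabla u|^3\\
&\le\int|\nabla\chi|^2|\nabla u|^2 .
\end{align*}
Caccioppoli's inequality gives $\iint_{Q_{2\rho}}|\nabla u|^2\le C\rho^n\sup_{Q_{3\rho}}u^2$. Integrate the differential inequality, and average over the starting time in $(-2\rho^2,-\rho^2)$. This yields
\[
\sup_{-\rho^2<t<0}\int_{B_\rho}|\nabla u(t)|^2\le C\rho^{n-2}\sup_{Q_{3\rho}}u^2\to0\qquad\text{as }\rho\to0 .
\]
On $\overline B_{r_0}\setminus B_\rho$, $u$ is smooth for $t$ near $0$. Hence $\nabla u(t)\to\nabla u(0)$ in $L^2(B_{r_0})$.\qed

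\subsection{Proof of Theorem \ref{th3}}
Translate so that $T=0$, and let $p=|x|^2/(2n)$. Put $w=0$ on the ice, and
\begin{equation}\label{radw}
w(t,x)=\int_{\lambda(t)}^{|x|}\rho^{1-n}\int_{\lambda(t)}^\rho\big(1+u(t,\xi)\big)\xi^{n-1}d\xi\,d\rho\qquad\text{for }|x|>\lambda(t).
\end{equation}
By \eqref{stefan}, the time derivative of the inner integral is $\rho^{n-1}\partial_\rho u$. Hence $\partial_tw=u$ and $\Delta w-\partial_tw=\chi_{\{|x|>\lambda(t)\}}$. Moreover $|\partial_tw|+|D^2w|\le C$ and $|w|\le C|x|^2$. In particular $w$ extends to $t=0$.

\textbf{Step 1: The blow-up.} We claim that $\lambda(t)=o(\sqrt{|t|})$. Otherwise $\lambda(-r_j^2)\ge cr_j$ for some $c\in(0,1)$ and $r_j\to0$. The function $|u|$ is subcaloric and vanishes on $\{-r_j^2\}\times B_{cr_j}$. Comparison with a caloric function gives $\sup_{Q_{r_j/2}}|u|\le(1-c')\sup_{Q_{r_j}}|u|$, with $c'>0$ independent of $j$. So $u\to0$ at $(0,0)$. For $|x|=cr_j$, formula \eqref{radw} then gives $w(0,x)=(1+o(1))p(x)$. But $w(0,x)=\int_{-r_j^2}^0u\,dt=o(r_j^2)$, a contradiction.

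It follows that any limit of $w_r-p$ is radial, caloric for $t<0$, and bounded by $C|x|^2$. By Liouville's theorem it has the form $c_0+c_1(t+p)$. It vanishes at $x=0$, so it is zero. This proves \eqref{sing} for $t\le0$. Interior estimates and the mean value inequality for $|u|$ now give $u\to0$ at $(0,0)$. By \eqref{radw}, $w>0$ in the water near $(0,0)$. Thus $w$ solves \eqref{obs} there.

\textbf{Step 2: The alternative.} Since $w$ is defined on all of $\RR^n$, we may first take $\eta\equiv1$ in Section \ref{s3}. Then all the errors $\EE$ vanish, and $h>0$ because $v=-p$ on a ball. The proof of Proposition \ref{freq} then needs no lower bound on $h$, and it yields $h\ge e^{-Cs}$. Restoring the cut-off changes $h$ by $\EE$, so Proposition \ref{freq} applies as stated. Since $v$ is radial, $k$ is an integer.

If $k=0$, Sections \ref{s4} and \ref{s5} apply with $m=0$ and $E=\overline B_1$. They give $\lambda(t)=(1+o(1))\lambda_n(|t|)$.

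Let $k\ge1$. Let $P$ be the normalised radial eigenfunction with $(\LL+1+k)P=0$ and $P(0)>0$, and put $Y=\langle v,P\rangle$. Then $|Y|/h\to1$. The set $K_s$ is a ball of radius $o(1)$ on which $p=|v|\le Ch$. So \eqref{ren} gives
\[
|Y'+kY|\le C|Y|^{n/2}.
\]
Since $|Y|$ decays exponentially and $n\ge3$, the function $e^{ks}Y$ tends to a limit $Y_\infty\ne0$. Thus $r^{-2k}V_r\to Y_\infty|t|^{k+1}P(x/\sqrt{|t|})$ for $x\neq0$, locally boundedly. Apply Lemma \ref{inner}(b) at $(-1,0)$, with $H=r^{2k}$ and $q_0=Y_\infty P(0)\ne0$. Since $w_r(-1,0)=0$, we must have $q_0<0$. The lemma then gives $\lambda(-r^2)/r=(c+o(1))r^k$ with $c>0$.\qed

\end{document}
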